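\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\med}{\mathrm{med}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calX}{\mathcal X}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\hG}{\widehat G}
\newcommand{\boxit}[1]{\begin{center}\framebox{\begin{minipage}{.94\textwidth}#1\end{minipage}}\end{center}}

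\begin{document}

\title{Rational growth in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the mapping class group of an orientable finite-type surface has a finite generating set for which its growth series is rational. This answers a question of Farb. For the same generating set, the geodesic words form a regular language, all geodesics are uniform hierarchy paths, and every pseudo-Anosov element is strongly contracting. The last statement answers a question recorded by Ding and Yang.

The proof starts from an idea in Durham's construction of cubical models: if each subsurface is charged only for the information not already recorded lower in the hierarchy, then distance becomes an exact sum. We construct an invariant metric of this kind which can be computed with finite memory along all hierarchy paths, and then convert it into a word metric.
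\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The work of Masur--Minsky \cite{MM99,MM00} describes word length in a mapping class group up to a multiplicative error, and this suffices for most questions about its large-scale geometry. Counting is an exception. The \emph{growth series} $\sum_{g\in G}z^{|g|_A}$ of a group $G$ with finite generating set $A$ depends on exact word lengths, and its rationality can depend on $A$ \cite{Sto96}. Cannon's theory of cone types \cite{Can84} shows that it is always rational for hyperbolic groups. Farb \cite[Section 3]{Far06} asked whether the mapping class group has rational growth for some generating set, and whether it does for every generating set.

The purpose of this article is to answer the first of these questions. Throughout, surfaces are connected, oriented, of finite type and without boundary. A surface $S$ of genus $g$ with $p$ punctures has complexity $\xi(S)=3g-3+p$.

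\boxit{\begin{thmi}\label{thmi:growth}
Let $\xi(S)\ge2$. Then $\Mod(S)$ has a finite symmetric generating set $A$ such that:
\begin{enumerate}
\item The geodesic words over $A$ form a regular language.
\item Some prefix-closed regular language of geodesic words maps bijectively to $\Mod(S)$.
\item The growth series of $\Mod(S)$ with respect to $A$ is a rational function.
\end{enumerate}
\end{thmi}}

When $\xi(S)\le1$ the group is virtually free or finite, and these statements are classical.

\subsection{Geodesics and contraction}

Rafi--Verberne \cite{RV21} found a generating set of a mapping class group for which geodesics do not project to uniform unparameterized quasi-geodesics in the curve graph, and for which a pseudo-Anosov axis is not strongly contracting. Ding--Yang \cite{DY26a} record as open whether \emph{some} finite generating set has a strongly contracting element. They also ask about purely exponential growth and about geodesic combings. For our generating set we have the following.

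\boxit{\begin{thmi}\label{thmi:geodesics}
For the generating set $A$ of Theorem \ref{thmi:growth}, every geodesic of the Cayley graph projects to a uniform unparameterized quasi-geodesic in the curve graph of every subsurface, annuli included.
\end{thmi}
\begin{cori}\label{cori:contract}
Every pseudo-Anosov element is strongly contracting in this Cayley graph. Moreover, there are $\omega,C>1$ such that the ball of radius $n$ has between $\omega^n/C$ and $C\omega^n$ elements for every $n$.
\end{cori}}

\begin{remark}
The set $A$ is very large, and we give no estimate of its size. We do not address the second of Farb's questions. We also do not claim that the language in Theorem \ref{thmi:growth}(2) has the fellow traveller property.
\end{remark}

\subsection{Exact sums from cubical models}

Behrstock--Hagen--Sisto \cite{BHS21} proved that the hull of finitely many points in a mapping class group is modeled by a CAT(0) cube complex. Durham \cite{Dur23} rebuilt these models inside a product of trees, with one tree for each relevant subsurface. His key step collapses the parts of each tree which are already accounted for by smaller subsurfaces. Distance in the model is then exactly the sum of the distances in the trees, and two hyperplanes cross only when their subsurfaces are disjoint.

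We use this idea rather than the model theorem itself. The models depend on the endpoints and on auxiliary choices, so their distances do not define a metric on the group. We therefore impose the same accounting globally. A path may cross a proper subsurface $Z$ in a single \emph{jump}. The ambient surface charges a fixed fee for the jump, and the rest of its cost is the distance already constructed for $Z$. The resulting metric is additive, up to a bounded error, along all hierarchy paths (Theorem \ref{thm:metric}).

The description of crossing hyperplanes also has a counterpart in the group. If two points lie between $x$ and $y$, then one is obtained from the other by a backward motion and a forward motion which \emph{commute exactly}, followed by a bounded correction (Lemma \ref{lem:corner}). This is why only a bounded amount of information has to pass through any intermediate point.

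\subsection{A motivating example}

In $\ZZ^2$, say that $h$ continues $g$ if their coordinates have matching signs. For the $\ell^1$-norm, the increment $|g+h|-|g|$ is then independent of $g$. For the $\ell^\infty$-norm it depends on the difference of the coordinates of $g$, which takes infinitely many values. We therefore aim for an $\ell^1$-type metric.

The stabilizer of a multicurve, however, is not a product. It is virtually a central extension of one, and two nearby paths in a subsurface can accumulate very different amounts of twisting about its boundary. We choose the jumps so that they do not twist at all, and we show that this choice can be made with finite memory (Proposition \ref{prop:section}).

\subsection{Related results}

Mosher \cite{Mos95} proved that mapping class groups are automatic, and Hamenst\"adt's preprint \cite{Ham09} constructs a biautomatic structure. The normal forms in these structures are quasi-geodesics, so they do not count elements by word length. For braid groups, Garside theory gives rational growth \cite{Cha95}, and gives strong contraction after dividing by the center \cite{CW24}. For general surfaces, pseudo-Anosov elements are strongly contracting in an injective space on which the group acts \cite{SZ}. Word metrics approximating that space were studied in \cite{DMZ}, and Ding--Yang \cite{DY26b} proved growth tightness and exponential genericity results for all generating sets.

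Several of our tools have precedents. The final counting argument follows Cannon \cite{Can84} and Neumann--Shapiro \cite{NS95}. Our finite-state functions are relatives of the combable functions of Calegari--Fujiwara \cite{CF10} and the regular cocycles of Neumann--Reeves \cite{NR97}. Boundary twisting is measured by the Nielsen--Thurston order, as in the Dehornoy floor; Rourke--Wiest \cite{RW00} computed such orders with automata. We also borrow rectangle covers from communication complexity and higher block presentations from symbolic dynamics.

\subsection{Outline of the paper}

Section \ref{sec:background} collects the coarse geometry we need. Section \ref{sec:products} constructs the untwisted lifts and proves the commutation statement. In Section \ref{sec:accounting} we develop a calculus for sets and functions which can be computed with finite memory. Section \ref{sec:metric} constructs the metric, together with a directed automaton computing it.

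A Cayley graph differs from such an automaton in two ways: its edges can be traversed backwards, and it has no states. Section \ref{sec:undirected} makes changes of direction expensive. Section \ref{sec:cayley} encodes the states by small cancellation words in a convex cocompact subgroup. The main results are deduced in Section \ref{sec:proofs}.

\section{Background on subsurface projections}\label{sec:background}

In this section we fix notation and prove three elementary lemmas about betweenness.

\subsection{Domains and projections}

Let $Y$ be a surface with $\xi(Y)\ge1$, and let $G=\Mod(Y)$. Fix a finite symmetric generating set $B$, with word length $|\cdot|$, and a complete marking $\mu$.

A \emph{domain} is an essential connected subsurface, up to isotopy, which is either an annulus about a non-peripheral curve or has complexity at least one. We write $U\subset W$ if $U=W$ or $U$ is a domain of $W$. An annulus about a boundary curve of $W$ counts as disjoint from $W$. Two domains \emph{overlap} if they are neither disjoint nor nested. We write $\partial W$ for the boundary multicurve of $W$, or for its core if $W$ is an annulus. A multicurve \emph{cuts} $W$ if its projection to the curve graph $\calC(W)$ is nonempty. For $x,y\in G$, let $\pi_W(x)$ be the projection of $x\mu$, and let $d_W(x,y)$ be the diameter of $\pi_W(x)\cup\pi_W(y)$.

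\begin{definition}
A triple $(x,p,y)$ is \emph{$D$-aligned in $W$} if $d_W(x,p)+d_W(p,y)\le d_W(x,y)+D$. It is \emph{$D$-aligned}, and $p$ is \emph{$D$-between} $x$ and $y$, if this holds for every domain $W$.
\begin{itemize}
\item A sequence is $D$-aligned if every triple of its terms, taken in order, is $D$-aligned.
\item A factorization $g\cdot h$ is $D$-aligned if $(1,g,gh)$ is.
\item A sequence $(m_i)$ is \emph{$D$-steady} if $d_Y(m_i,m_j)\ge|i-j|/D-D$ for all $i,j$.
\item A pair $(x,y)$ is an \emph{$R$-move in $Z$} if $d_U(x,y)\le R$ for all $U\not\subset Z$.
\end{itemize}
\end{definition}

A quantity is \emph{bounded} if it has a bound depending only on $Y$, on choices already fixed, and on the constants in the hypotheses at hand. We write $a\approx b$ if $a-b$ is bounded, and we call two points \emph{close} if their distance is bounded. When we omit the constant from ``aligned'', ``steady'' or ``move'', it is bounded in this sense.

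The triangle inequality shows that a concatenation of aligned sequences is aligned if its sequence of breakpoints is aligned. We use this without comment.

\subsection{Basic facts}

There is a constant $E$ for which the following hold; see \cite{MM99,MM00,Beh06,BM11,BKMM12}.

\begin{enumerate}
\item[(P1)] Each $\calC(W)$ is $E$-hyperbolic, and $d_W(x,y)\le E|x^{-1}y|+E$. For each $R$, only finitely many $g$ satisfy $d_W(1,g)\le R$ for all $W$.
\item[(P2)] (Bounded geodesic image) If $U\subsetneq W$ and $d_U(x,y)>E$, then $\pi_W(\partial U)$ is within $E$ of every geodesic from $\pi_W(x)$ to $\pi_W(y)$.
\item[(P3)] (Behrstock inequality) If $U$ and $W$ overlap, then $\min\{d_U(x,\partial W),d_W(x,\partial U)\}\le E$.
\item[(P4)] (Medians) For all $x,y,z$, some point $\med(x,y,z)$ is $E$-between each two of them.
\item[(P5)] (Hierarchy paths) Any $x,y$ are joined by an $E$-aligned sequence whose steps have word length at most $E$. It can be divided into at most $d_Y(x,y)+E$ consecutive stretches so that, for each stretch, its endpoints $x',y'$ and some curve $v$ satisfy $d_U(x',y')\le E$ for all $U$ cut by $v$.
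\item[(P6)] (Product regions) Identify the interior of a non-annular domain $Z$ with a standard punctured surface. There is a map $\rho_Z:G\to\Mod(Z)$ such that $\pi_U(\rho_Z(x))$ is within $E$ of $\pi_U(x)$ for all $U\subset Z$. Also, for each $R$, only finitely many multicurves $\sigma$ satisfy $d_W(1,\sigma)\le R$ for all $W$ cut by $\sigma$.
\end{enumerate}

The stretches in (P5) correspond to the vertices of the main geodesic of a hierarchy.

Suppose that $a$ and $b$ are between $x$ and $y$. We put $a\wedge b=\med(x,a,b)$ and $a\vee b=\med(y,a,b)$. In each $\calC(U)$ these points lie near a geodesic from $x$ to $y$, close to the earlier and the later of $a,b$ respectively.

\subsection{Aligned sequences}

The first lemma says that alignment can be certified by finitely much information.

\begin{lemma}\label{lem:directions}
For each $D$ there are $D'$ and a finite partition of $G$ such that, if $g\cdot h$ is $D$-aligned and $g'$ lies in the same class as $g$, then $g'\cdot h$ is $D'$-aligned.
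\end{lemma}

\begin{proof}
Suppose that $z$ is $2E$-between $1$ and $g^{-1}$, and also $2E$-between $1$ and $h$. Then $2d_W(1,z)\le D+4E$ for all $W$, so $|z|\le R$ for some $R=R(D)$.

Classify $g$ by the set of $z$ with $|z|\le R+E$ which are $2E$-between $1$ and $g^{-1}$. Let $m=\med(1,g'^{-1},h)$. The points of a hierarchy path from $1$ to $m$ are $2E$-between $1$ and each of $g'^{-1},h$. By the previous paragraph, this path cannot leave the ball of radius $R$. Hence $|m|\le R$, and $(g'^{-1},1,h)$ is aligned.
\end{proof}

\begin{lemma}[Localization]\label{lem:localize}
Let $m_0,\dots,m_n$ be $D$-aligned in $Y$, and let $W$ be a proper domain. There are $i\le j$ such that $\{m_0,\dots,m_i\}$ and $\{m_j,\dots,m_n\}$ each project to a set of diameter at most $E$ in $\calC(W)$, and $d_Y(m_l,\partial W)$ is bounded for $i<l<j$.
\end{lemma}

\begin{proof}
Take $i$ maximal and $j$ minimal with the first property, and replace $j$ by $i$ if $j<i$. For $i<l<j$, (P2) puts $\partial W$ near a geodesic from $m_0$ to $m_l$ and near a geodesic from $m_l$ to $m_n$. It is therefore near $m_l$.
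\end{proof}

In particular, the whole sequence is aligned in $W$ as soon as $m_i,\dots,m_j$ is.

\begin{lemma}[Straddling]\label{lem:straddle}
Let $m_0,\dots,m_n$ be $D$-aligned and $D$-steady, and let $p$ be $D$-between $m_0$ and $m_n$. There are $i\le j$, with $j-i$ bounded, such that $(m_i,p,m_j)$ is aligned.
\end{lemma}

\begin{proof}
Put $t=d_Y(m_0,\cdot)$ and take $r$ large compared to $D$ and $E$. Let $i$ be the last index with $t(m_i)\le t(p)-r$, or $0$ if there is none. Let $j$ be the first index with $t(m_j)\ge t(p)+r$, or $n$ if there is none. Then $i\le j$, steadiness bounds $j-i$, and $(m_i,p,m_j)$ is aligned in $Y$.

Let $W$ be proper. If $d_W(m_0,m_i)>E$, then $\partial W$ is far from a geodesic from $p$ to $m_j$, so $d_W(p,m_j)\le E$ by (P2). Similarly, $d_W(m_j,m_n)>E$ implies $d_W(m_i,p)\le E$. In both cases the triple is aligned in $W$. In the remaining case it inherits alignment from $(m_0,p,m_n)$.
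\end{proof}

\section{Untwisted lifts and commuting motions}\label{sec:products}

In this section we extract two exact statements from the coarse structure of product regions. The first involves the following notion.

\begin{definition}\label{defn:fs}
A function $\Phi$ from $G$ to a group is \emph{finite-state} if for each $D$ there is a finite partition of $G$ such that
$$\Phi(g)^{-1}\Phi(gh)=\Phi(g')^{-1}\Phi(g'h)$$
whenever $g\cdot h$ is $D$-aligned and $g'$ lies in the same class as $g$.
\end{definition}

Fix a finite set $\calZ$ of representatives for the $G$-orbits of proper domains.

\subsection{Untwisted lifts}

If $Z\in\calZ$ is an annulus with Dehn twist $T$, put $s_Z(n)=T^n$ for $n\in\ZZ$.

Now let $Z\in\calZ$ be non-annular. Let $H=\Mod(Z)$ be the mapping class group of its interior, and let $H_0$ be the pure subgroup. Let $\Gamma$ be the group of mapping classes of $Z$ fixing the boundary pointwise and fixing each puncture. This is a central extension of $H_0$ by the boundary twists $T_\beta$, and it maps naturally to $G$.

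Give the interior of $Z$ a complete hyperbolic metric of finite area. For each boundary component $\beta$, identify the universal cover with the upper half-plane so that $\infty$ is a cusp over $\beta$ with stabilizer generated by $z\mapsto z+1$. Lift homeomorphisms so that they fix the corresponding boundary line pointwise. This gives an action of $\Gamma$ on $\mathbb R$ by increasing homeomorphisms commuting with $z\mapsto z+1$. With a suitable sign convention $T_\beta$ acts as this translation, and the other boundary twists act trivially.

Choose a cusp point $o_\beta\in\mathbb R$ whose vertical line projects to a simple ideal arc $a_\beta$. Each $h\in H_0$ has a unique lift $\tilde h\in\Gamma$ such that
$$\tilde h\,o_\beta\in[o_\beta,o_\beta+1)\quad\text{for every }\beta.$$
Fix representatives $c$, including $1$, for the cosets $H_0c$. Define $s_Z:H\to G$ by letting $s_Z(hc)$ be the image of $\tilde h$.

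\begin{lemma}\label{lem:coarse section}
The pair $(1,s_Z(h))$ is a move in $Z$. If $Z$ is non-annular, then $\rho_Z(s_Z(h))$ is close to $h$.
\end{lemma}

\begin{proof}
The second statement is immediate. If $\partial Z$ cuts $U$, then both points project near $\pi_U(\partial Z)$. If $U$ is disjoint from $Z$ and is not a boundary annulus, then any element supported in $Z$ has bounded displacement on $\calC(U)$.

It remains to consider the annulus about a boundary curve of a non-annular $Z$. Fix a lift of this curve, and lift $s_Z(h)$ so that it fixes this line. On each of the two complementary arcs of the circle at infinity, the lift preserves order and commutes with translation along the line. It also moves some point by at most one period. On a side adjacent to $Z$ this follows from the definition of $\tilde h$, and on any other side it has fixed points. Hence it moves every point by at most two periods, and its displacement in the annular curve graph is bounded.
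\end{proof}

\begin{proposition}\label{prop:section}
For non-annular $Z$, the function $s_Z:H\to G$ is finite-state.
\end{proposition}

\begin{proof}
First let $g,h\in H_0$. Fix $\beta$, write $o=o_\beta$, and put $\eta(g)=\tilde g^{-1}o+1\in(o,o+1]$. Then
$$\tilde g\tilde h=\widetilde{gh}\prod_\beta T_\beta^{\epsilon_\beta},$$
where $\epsilon_\beta=1$ if $\tilde ho\ge\eta(g)$, and $\epsilon_\beta=0$ otherwise.

\begin{claim}\label{claim:separate}
For each $D$, some finite set $\Xi\subset[o,o+1]$ meets the closed interval between $\eta(g)$ and $\tilde ho$ whenever $g\cdot h$ is $D$-aligned.
\end{claim}

\begin{proof}
Exhaust the cusp points in $[o,o+1]$, which are dense, by finite sets $\Xi_n$. Suppose that the claim fails for $\Xi_n$ at the pair $(g_n,h_n)$. After passing to a subsequence, $\eta(g_n)$ and $\tilde h_no$ converge to a common point $\zeta$. Both sequences eventually avoid $\zeta$, since they consist of cusp points outside $\Xi_n$. Their vertical lines project to the simple arcs $g_n^{-1}a_\beta$ and $h_na_\beta$.

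A simple geodesic which enters a sufficiently small cusp neighborhood must end at that cusp. Thus $\zeta$ is not a cusp point, and the ray towards $\zeta$ projects to a simple ray in a compact part of $Z$. Its accumulation set contains a minimal lamination $\Lambda$, and every Hausdorff limit of either sequence of arcs contains $\Lambda$.

Suppose that $\Lambda$ is not a closed curve, and let $W\subset Z$ be the domain it fills. Each sequence of arcs contains longer and longer segments in $W$ which follow leaves of $\Lambda$. The same is then true of curves in their projections to $W$. By Klarreich's theorem \cite{Kla22,Ham06}, both sequences of projections converge to $\Lambda\in\partial\calC(W)$.

Suppose instead that $\Lambda$ is a closed curve, with annulus $W$. The simple ray spirals onto $\Lambda$, so $\zeta$ is an endpoint of a lift of $\Lambda$. For large $n$, this lift separates $\infty$ from both $\eta(g_n)$ and $\tilde h_no$; otherwise the corresponding vertical line would cross its translate along the lift. Both sequences of arcs therefore twist about $\Lambda$ by amounts tending to infinity, with the same sign.

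In either case, the Gromov product of $\pi_W(g_n^{-1})$ and $\pi_W(h_n)$ at $\pi_W(1)$ tends to infinity. This contradicts the $D$-alignment of $(g_n^{-1},1,h_n)$.
\end{proof}

Classify $g\in H_0$ by recording, for each $\beta$, the point of $\Xi$ or the component of its complement which contains $\eta(g)$. If $g\cdot h$ is $D$-aligned, the claim shows that replacing $g$ by another element of its class does not change any $\epsilon_\beta$. So it does not change $\tilde g^{-1}\widetilde{gh}$.

For a general product $gc\cdot h$, write $ch=kc'$ with $k\in H_0$. Then $k$ depends only on $c$ and $h$, and $g\cdot k$ is aligned. It thus suffices to record $c$ as well.
\end{proof}

\subsection{Commuting motions}

Let $\Rel_L(y)=\{U: d_U(1,y)>L\}$. Its \emph{blocks} are the classes of the equivalence relation generated by non-disjointness. Each block fills a domain, and different blocks fill disjoint domains.

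\begin{lemma}\label{lem:pieces}
For each $L\ge E$ there is a finite set $\Sigma\subset G$ with the following property. Suppose that the domains $F_1,\dots,F_r$ filled by the blocks of $\Rel_L(y)$ are proper. Then $F_j=c_jZ_j$ with $c_j\in\Sigma$ and $Z_j\in\calZ$, and
$$y=g_1\cdots g_r\,b,\qquad g_j=c_j\,s_{Z_j}(h_j)\,c_j^{-1},\qquad b\in\Sigma.$$
The $g_j$ commute. For $I\subset\{1,\dots,r\}$, the projection of $\prod_{j\in I}g_j$ to $U$ is close to $\pi_U(y)$ if $U\subset F_j$ for some $j\in I$, and is close to $\pi_U(1)$ otherwise.
\end{lemma}

\begin{proof}
Suppose that $\partial F_j$ cuts $W$. Then $W$ is contained in no $F_i$, so $d_W(1,y)\le L$. Some member $U$ of the $j$th block overlaps $W$ or is properly contained in it. By (P3) or (P2), $\pi_W(\partial U)$ lies near a geodesic from $\pi_W(1)$ to $\pi_W(y)$. Hence $d_W(1,\partial F_j)$ is bounded. By (P6), there are finitely many possibilities for $F_j$, so we may take the $c_j$ in a finite set.

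Choose $h_j$ so that $g_j$ and $y$ have close projections to all $U\subset F_j$. For non-annular $F_j$ take $h_j=\rho_{Z_j}(c_j^{-1}y)$, and for an annulus take a suitable exponent. The $g_j$ have disjoint supports, so they commute and preserve each $F_i$. By Lemma \ref{lem:coarse section}, multiplying any subproduct by a further $g_j$ is a move in $F_j$. Since $r$ is bounded, the statement about projections follows. In particular $g_1\cdots g_r$ and $y$ have close projections to every domain, and (P1) gives $b$.
\end{proof}

\begin{lemma}[Corners]\label{lem:corner}
For each $D$ there is a finite list of triples $(G_1,G_2,b)$, where $G_1,G_2\le G$ commute elementwise and $b\in G$, with the following property. If $1$ and $m$ are both $D$-between $x$ and $y$, then for some triple
$$m=\alpha\beta b,\qquad \alpha\in G_1,\quad\beta\in G_2,$$
and both $(x,\alpha,m)$ and $(m,\beta,y)$ are aligned.
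\end{lemma}

\begin{proof}
Take $L$ large compared to $D$. Call $U\in\Rel_L(m)$ \emph{backward} if $d_U(x,m)<d_U(x,1)$, and \emph{forward} otherwise. Let $U$ be backward and $V$ forward. Up to bounded error, the four points $1,m,1\wedge m,1\vee m$ realize all four elements of
$$\{\pi_U(1),\pi_U(m)\}\times\{\pi_V(1),\pi_V(m)\}.$$
If $U$ and $V$ overlap, one of these points contradicts (P3). If $U\subsetneq V$, two of them are close to each other and far from $\partial U$ in $\calC(V)$, but far apart in $\calC(U)$. This contradicts (P2), and the case $V\subsetneq U$ is symmetric. Thus $U$ and $V$ are disjoint, and each block is entirely backward or entirely forward.

If a block fills $Y$, use $(G,1,1)$ or $(1,G,1)$. Otherwise apply Lemma \ref{lem:pieces} to $m$. Let $G_1$ and $G_2$ be generated by the elements supported in the backward and forward $F_j$ respectively, and let $\alpha$ and $\beta$ be the corresponding products of the $g_j$. In each curve graph, $\alpha$ is close to the earlier of $1,m$ and $\beta$ is close to the later. The alignment statements follow.
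\end{proof}

\section{Finite-state accounting}\label{sec:accounting}

In this section we develop a way of proving that a length function is finite-state. A \emph{length function} is a symmetric, subadditive function $\ell:G\to\mathbb N$ with $\ell(1)=0$, and we write $\ell(x,y)=\ell(x^{-1}y)$. Let $\hG=G\times\ZZ$, where the second coordinate will record cost.

\subsection{Splitting}

\begin{definition}
Let $P,P'\subset\hG$. We say that $P$ \emph{splits inside} $P'$ if, for each $D$, there are finitely many pairs $(M,N)$ of subsets of $\hG$, called \emph{rectangles}, such that:
\begin{enumerate}
\item $MN\subset P'$ for each rectangle.
\item If $(g_1g_2,n)\in P$ and $g_1\cdot g_2$ is $D$-aligned, then $(g_1,n_1)\in M$ and $(g_2,n_2)\in N$ for some rectangle and some $n_1+n_2=n$.
\end{enumerate}
A set is \emph{splittable} if it splits inside itself.
\end{definition}

Finite sets are splittable, by (P1). Splittable sets are closed under finite unions, under translation on either side, and under the reversal $(g,n)\mapsto(g^{-1},n)$.

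\begin{lemma}[Products]\label{lem:product}
Suppose that $P_i$ splits inside $P_i'$ for $i=1,2$, and fix $D_0$. The set of products $(k_1,n_1)(k_2,n_2)$, with $(k_i,n_i)\in P_i$ and $k_1\cdot k_2$ being $D_0$-aligned, splits inside $P_1'P_2'$.
\end{lemma}

\begin{proof}
Let $k_1k_2=g_1\cdot g_2$ be a $D$-aligned factorization. Apply Lemma \ref{lem:corner} with $x=g_1^{-1}$, $y=g_2$ and $m=g_1^{-1}k_1$. Since $\alpha$ and $\beta$ commute, we obtain aligned factorizations
$$k_1=(g_1\alpha)\cdot(\beta b),\qquad k_2=(b^{-1}\alpha^{-1})\cdot(\beta^{-1}g_2).$$
They are covered by rectangles $(M_1,N_1)$ and $(M_2,N_2)$ from finite lists. Put
\begin{align*}
M&=\{(g,i_1+i_2): (g\alpha',i_1)\in M_1\text{ and }(b^{-1}\alpha'^{-1},i_2)\in M_2\text{ for some }\alpha'\in G_1\},\\
N&=\{(h,j_1+j_2): (\beta'b,j_1)\in N_1\text{ and }(\beta'^{-1}h,j_2)\in N_2\text{ for some }\beta'\in G_2\}.
\end{align*}
There are finitely many such pairs, and this one covers $g_1\cdot g_2$. Since
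$$(g\alpha')(\beta'b)(b^{-1}\alpha'^{-1})(\beta'^{-1}h)=gh$$
for all $\alpha'\in G_1$ and $\beta'\in G_2$, we have $MN\subset M_1N_1M_2N_2\subset P_1'P_2'$.
\end{proof}

A \emph{system} is a finite directed graph whose edges are labeled by splittable sets. A \emph{run} is an edge path together with one element from each successive label. Its \emph{value} is their product, and its \emph{trace} is the sequence of partial products in $G$, starting from $1$.

\begin{proposition}[Runs]\label{prop:runs}
Fix $D_0$ and vertices $u,v$ of a system. The values of the runs from $u$ to $v$ with $D_0$-aligned, $D_0$-steady trace split inside the values of all runs from $u$ to $v$.
\end{proposition}

\begin{proof}
For runs along a fixed edge path, this follows from Lemma \ref{lem:product} by induction. It therefore holds for runs of bounded length.

Consider a general run and a $D$-aligned factorization of its value. By Lemma \ref{lem:straddle}, the cutting point lies between the ends of a subrun of bounded length, say from $u'$ to $v'$. The resulting factorization of that subrun is covered by a rectangle $(M,N)$ from a finite list. Let $Q$ and $Q'$ be the sets of values of all runs from $u$ to $u'$ and from $v'$ to $v$. Then $(QM,NQ')$ is the required rectangle.
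\end{proof}

\begin{lemma}[Lifting]\label{lem:lift}
Let $Z\in\calZ$ be non-annular, and let $P\subset\Mod(Z)\times\ZZ$ be splittable. Then $\{(s_Z(h),n):(h,n)\in P\}$ is splittable in $\hG$. For an annulus, $\{(s_Z(n),n):n\ge0\}$ is splittable.
\end{lemma}

\begin{proof}
Write $s=s_Z$. Let $s(h)=g_1\cdot g_2$ be $D$-aligned, and put $h_1=\rho_Z(g_1)$ and $h_2=h_1^{-1}h$. By Lemma \ref{lem:coarse section} and (P1), $h_1\cdot h_2$ is aligned and $g_1=s(h_1)b$, with $b$ in a finite set. Cover $h_1\cdot h_2$ by a rectangle $(M,N)$ for $P$, with costs $n_1,n_2$.

Let $M'$ consist of the pairs $(s(h_1')b,n_1')$ for which $(h_1',n_1')\in M$ and $h_1'$ is in the class of $h_1$ given by Proposition \ref{prop:section}. For such a pair,
$$s(h_1')b\,g_2=s(h_1')s(h_1)^{-1}s(h_1h_2)=s(h_1'h_2).$$
So $M'(g_2,n_2)$ lies in the lifted set. There are finitely many sets $M'$, and we pair each with the set of all its right multipliers into the lifted set.

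For an annulus, $g_1=s(j)b$ with $0\le j\le n$ and $b$ in a finite set, which gives one rectangle for each $b$.
\end{proof}

\subsection{Lengths}

We will use the following observation twice. Suppose that $(M,N)$ is a nonempty rectangle and that $n\ge\ell(g)-C$ for all $(g,n)\in MN$. Fixing one element of each side shows that $n-\ell(g)$ is bounded below on $M\cup N$. Consequently,
\begin{equation}\label{eq:normal}
n_1\approx\ell(g_1)\quad\text{whenever }(g_1,n_1)\in M,\ (g_2,n_2)\in N\text{ and }n_1+n_2\le\ell(g_1g_2)+C.
\end{equation}

\begin{lemma}\label{lem:length}
If the graph of a length function $\ell$ splits inside $\{(g,n):n\ge\ell(g)\}$, then $\ell$ is finite-state.
\end{lemma}

\begin{proof}
Given $D$, take $D'\ge D$ from Lemma \ref{lem:directions}, and take rectangles for $D'$. Let $R$ be a common bound in \eqref{eq:normal}. Refine the partition of Lemma \ref{lem:directions} by recording whether $(g,\ell(g)+j)\in M$, for each rectangle and each $|j|\le R$.

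Let $g\cdot h$ be $D$-aligned, and let $g'$ be equivalent to $g$. Some rectangle has $(g,\ell(g)+j)\in M$ and $(h,n_2)\in N$, where $|j|\le R$ and $j+n_2=\ell(gh)-\ell(g)$. Then $(g',\ell(g')+j)\in M$, and so
$$\ell(g'h)-\ell(g')\le\ell(gh)-\ell(g).$$
Since $g'\cdot h$ is $D'$-aligned, the same argument gives the opposite inequality.
\end{proof}

\subsection{Automata}

An \emph{automaton} over $G$ is a finite directed graph with edges labeled by elements of $G$. A path $c$ has a label $\bar c\in G$, a length $|c|$, a value $(\bar c,|c|)$, and a trace of partial products. Let $P_{uv}$ be the set of values of paths from $u$ to $v$.

\begin{definition}\label{defn:compute}
An automaton with an initial vertex and a set of terminal vertices \emph{computes} $\ell$ if:
\begin{enumerate}
\item Every vertex lies on a path from the initial vertex to a terminal vertex.
\item The values of such paths are exactly the pairs $(g,\ell(g))$.
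\item Every $P_{uv}$ is splittable.
\end{enumerate}
It \emph{tracks} a function $\Phi$ if, for each edge $e$, the element $\Phi(g)^{-1}\Phi(g\bar e)$ is the same for all labels $g$ of paths from the initial vertex to the source of $e$.
\end{definition}

Conditions (1) and (2) give a constant $C$ such that $|c|\ge\ell(\bar c)-C$ for every path $c$.

\begin{proposition}[Tightening]\label{prop:tighten}
Let $\calX$ be a strongly connected automaton with a base vertex $*$. Suppose that the least length $\ell(g)$ of a loop at $*$ with label $g$ defines a length function. Call these shortest loops \emph{optimal}, and call their subpaths \emph{tight}. Assume that:
\begin{enumerate}
\item The traces of tight paths are uniformly aligned.
\item For all $u,v$, the values of tight paths from $u$ to $v$ split inside $P_{uv}$.
\end{enumerate}
Then $\ell$ is finite-state, and for every finite-state $\Phi$ some automaton computes $\ell$ and tracks $\Phi$.
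\end{proposition}

\begin{proof}
Lemma \ref{lem:length} and the case $u=v=*$ show that $\ell$ is finite-state. By joining each vertex to and from $*$, we find $C$ such that $|c|\ge\ell(\bar c)-C$ for all paths, and $|c|\le\ell(\bar c)+C$ for tight paths.

Let $\gamma$ be a path starting at $*$. A \emph{completion} of $\gamma$ is a path $c$ such that $\gamma c$ is optimal. The \emph{profile} of $\gamma$ consists of its final vertex, its set of completions, and the elements $\Phi(\bar\gamma)^{-1}\Phi(\bar\gamma\bar c_0)$ for all initial segments $c_0$ of completions.

\begin{claim}\label{claim:profile}
For each $D$ there is a finite partition of $G$ with the following property. Let $\gamma,\gamma'$ be paths from $*$ to the same vertex, with values $(gh,n+k)$ and $(g'h,n'+k)$. Suppose that $g\cdot h$ is $D$-aligned, that $g'$ is equivalent to $g$, and that $n-\ell(g)=n'-\ell(g')$. Then $\gamma$ and $\gamma'$ have the same profile.
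\end{claim}

\begin{proof}
Let the partition refine that of Lemma \ref{lem:directions}, so that $g'\cdot h$ is also aligned. Suppose that $c$ completes $\gamma$. By assumption (1), $g\cdot h\bar c_0$ is aligned for each initial segment $c_0$ of $c$, with a constant depending only on $D$. Refine the partition so that Definition \ref{defn:fs} holds for $\ell$ and $\Phi$ at this constant.

Then $\ell(g'h\bar c)-\ell(g')=\ell(gh\bar c)-\ell(g)$, so $c$ completes $\gamma'$. Comparing the increments of $\Phi$ along $h$ and along $h\bar c_0$ shows that the remaining data agree. The argument is symmetric in $\gamma,\gamma'$.
\end{proof}

Taking $h=1$ and $k=0$, we see that paths with a completion have only finitely many profiles. These profiles are the vertices of our automaton. The profile of $\gamma e$ is determined by $e$ and the profile of $\gamma$. Whenever $e$ begins a completion, join these two profiles by an edge labeled $\bar e$. The initial vertex is the profile of the empty path, and the terminal vertices are the profiles ending at $*$. The automaton tracks $\Phi$, and conditions (1) and (2) of Definition \ref{defn:compute} hold.

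For condition (3), let $a,b$ be profiles ending at $u,v$. Fix a path $\gamma_a$ with profile $a$ and value $(g_a,n_a)$. Then $P_{ab}$ consists of the values of those paths $c$ in $\calX$ for which $\gamma_ac$ has profile $b$. All such paths are tight.

Assumption (2) covers a $D$-aligned factorization of such a value by a rectangle $(M,N)$ inside $P_{uv}$, with factors $(h_1,k_1)$ and $(h_2,k_2)$. By \eqref{eq:normal}, the integer $n_a+k_1-\ell(g_ah_1)$ lies in a finite range. Since $g_a$ is fixed, $g_ah_1\cdot h_2$ is aligned. Subdivide $M$ according to this integer and the class of $g_ah_1$ in Claim \ref{claim:profile}. If $M'$ is the part containing $(h_1,k_1)$, the claim gives $M'(h_2,k_2)\subset P_{ab}$. Only finitely many parts $M'$ occur, so $P_{ab}$ is splittable.
\end{proof}

\section{An exact hierarchical metric}\label{sec:metric}

In this section we construct, by induction on complexity, a length function $\ell^Y$ on $\Mod(Y)$ for each homeomorphism type of surface.

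Suppose that this has been done for complexity less than $\xi(Y)$. For a proper non-annular domain $Z$ and $x,y\in G$, put $\ell_Z(x,y)=\ell^Z(\rho_Z(x),\rho_Z(y))$. Since $\ell^Z$ is invariant under all of $\Mod(Z)$, the choices in (P6) affect this only by a bounded amount. In particular $\ell_{gZ}(gx,gy)\approx\ell_Z(x,y)$. For an annulus put $\ell_Z=d_Z$ and $\ell^Z(n)=|n|$.

\begin{theorem}\label{thm:metric}
If $\xi(Y)\ge1$, then $G$ has a length function $\ell=\ell^Y$, comparable to word length, such that:
\begin{enumerate}
\item[(M1)] If $(x,p,y)$ is $D$-aligned, then $\ell(x,p)+\ell(p,y)\approx\ell(x,y)$. Conversely, a bound on the difference of these quantities implies alignment.
\item[(M2)] If $(x,y)$ is an $R$-move in a proper domain $Z$, then $\ell(x,y)\approx\ell_Z(x,y)$.
\item[(M3)] For every finite-state $\Phi$, some automaton computes $\ell$ and tracks $\Phi$.
\end{enumerate}
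\end{theorem}

The proof occupies the rest of the section. We assume the theorem in smaller complexity, which is vacuous when $\xi(Y)=1$. Thus each $\ell_Z$ is additive on aligned triples, up to bounded error.

\subsection{Chains of moves}

A \emph{$(k,R)$-chain} is a sequence $m_0,\dots,m_j$, with $j\le k$, together with proper domains $Z_i$ such that $(m_{i-1},m_i)$ is an $R$-move in $Z_i$. Its \emph{weight} is $\sum_i\ell_{Z_i}(m_{i-1},m_i)$. We first show that the weight of an aligned chain essentially depends only on its endpoints.

\begin{lemma}\label{lem:rates}
If $(x,y)$ is an $R$-move in each of the proper domains $Z$ and $V$, then $\ell_Z(x,y)\approx\ell_V(x,y)$.
\end{lemma}

\begin{proof}
Take $x=1$ and apply Lemma \ref{lem:pieces} with $L\ge R$. Each $F_j$ is contained in both $Z$ and $V$. The partial products of the $g_j$ form an aligned sequence whose $j$th step is a move in $F_j$. By (M1) and (M2) for $Z$, we have $\ell_Z(1,y)\approx\sum_j\ell_{F_j}(1,y)$. This formula is immediate if $Z$ is an annulus or equals some $F_j$. The same formula holds for $V$.
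\end{proof}

\begin{lemma}\label{lem:chains}
Two $D$-aligned $(k,R)$-chains from $x$ to $y$ have the same weight up to bounded error.
\end{lemma}

\begin{proof}
We first explain how to cut an aligned chain $(m_i)$ at a point $p$ between $x$ and $y$. Let $a,b$ be between $x$ and $y$. Each side of the square $a\wedge b,\ a,\ a\vee b,\ b$ forms an aligned triple with each adjacent side. Computing the two diagonals in both ways gives $\ell_Z(a\wedge b,a)\approx\ell_Z(b,a\vee b)$. In other words, $v_Z=\ell_Z(x,\cdot)$ satisfies
\begin{equation}\label{eq:modular}
v_Z(a)+v_Z(b)\approx v_Z(a\wedge b)+v_Z(a\vee b).
\end{equation}

Up to bounded adjustments of their endpoints, $(m_i\wedge p)$ and $(m_i\vee p)$ are aligned chains from $x$ to $p$ and from $p$ to $y$, with the same domains $Z_i$. In each of the three chains, the weight of the $i$th step is the increment of $v_{Z_i}$, up to bounded error. By \eqref{eq:modular}, the two new weights add up to the old one, again up to bounded error.

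Cut the first chain successively at the points of the second. This reduces us to the case where the second chain is a single move, in a domain $V$. By alignment, each step of the first chain is then also a move in $V$. Lemma \ref{lem:rates} shows that its weight is $\sum_i\ell_V(m_{i-1},m_i)\approx\ell_V(x,y)$, up to bounded error.
\end{proof}

\subsection{Jumps}

A \emph{jump} is right multiplication by an element of $B$, with \emph{toll} $0$, or by an element $s_Z(h)^{\pm1}$ with $Z\in\calZ$, with toll $\ell^Z(h)$. By Lemma \ref{lem:coarse section}, every jump is a move whose weight is its toll, up to bounded error.

Apply Lemma \ref{lem:pieces} to each stretch in (P5). The filled domains are proper because the curve $v$ does not cut them. We obtain a \emph{standard chain} from $x$ to $y$, and we denote its weight by $\lambda(x,y)$. There is a constant $C_1$ such that:
\begin{itemize}
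\item The standard chain is $C_1$-aligned and consists of at most $C_1(d_Y(x,y)+1)$ steps, each a $C_1$-move.
\item The points $x,y$ are joined by at most $C_1(d_Y(x,y)+1)$ jumps, of total toll at most $\lambda(x,y)+C_1(d_Y(x,y)+1)$.
\end{itemize}
For the second statement, write the elements $c_j^{\pm1}$ and $b$ of Lemma \ref{lem:pieces} as words in $B$.

Consider points in a set of bounded $d_Y$-diameter. By Lemma \ref{lem:chains}, up to bounded error, $\lambda$ is symmetric, is additive on aligned triples, and equals the weight on a single move. It follows that
$$\lambda(x,p)+\lambda(p,y)\approx\lambda(x,y)+2\lambda(p,\med(x,p,y)).$$
In particular $\lambda$ satisfies the triangle inequality up to bounded error. Therefore any sequence $m_0,\dots,m_k$ of $k$ jumps satisfies, for each $i$,
\begin{equation}\label{eq:toll}
\text{total toll}\ \ge\ \lambda(m_0,m_k)+2\lambda\big(m_i,\med(m_0,m_i,m_k)\big)-C(k).
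\end{equation}
Note also that bounds on $d_Y(x,y)$ and $\lambda(x,y)$ bound $|x^{-1}y|$, by (P1).

For a large integer $K$, give each jump the cost $K+\text{toll}$. Define $\ell(g)$ to be the least cost of a sequence of jumps from $1$ to $g$. This is a length function. Neither $C_1$ nor $C(k)$ depends on $K$.

\begin{lemma}\label{lem:minimizers}
If $K$ is large enough, then minimizing sequences of jumps are uniformly steady and aligned.
\end{lemma}

\begin{proof}
Consider $k$ consecutive jumps of a minimizing sequence, from $x$ to $y$, and let $\tau$ be their total toll. Comparison with the standard chain gives
\begin{equation}\label{eq:compare}
Kk+\tau\le(K+1)C_1(d_Y(x,y)+1)+\lambda(x,y).
\end{equation}
Fix $k_0$. For $k\le k_0$, the distance $d_Y(x,y)$ is bounded independently of $K$. So \eqref{eq:toll} and \eqref{eq:compare} give $k\le C_1(d_Y(x,y)+1)+1$ once $K$ is large in terms of $k_0$. Thus the sequence is a $k_0$-local quasi-geodesic in $\calC(Y)$, with constants independent of $k_0$. Choose $k_0$ so that such a sequence is a global quasi-geodesic, and then fix $K$. Minimizing sequences are now steady and aligned in $Y$.

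For any $k$, \eqref{eq:toll} and \eqref{eq:compare} bound the distance from each intermediate point $m_i$ to $\med(x,m_i,y)$ in terms of $k$. So every subsequence of boundedly many consecutive jumps is aligned. Lemma \ref{lem:localize} and steadiness show that the whole sequence is aligned.
\end{proof}

\subsection{Proof of Theorem \ref{thm:metric}}

\underline{Additivity}: If $d_Y(x,y)$ is bounded, then a minimizing sequence has boundedly many jumps. By \eqref{eq:toll} and \eqref{eq:compare}, $\ell(x,y)\approx\lambda(x,y)$. This proves (M2).

Let $p$ be $D$-between $x$ and $y$, and take a minimizing sequence $(m_i)$. Lemma \ref{lem:straddle} provides $i\le j$, with $j-i$ bounded, such that $p$ is between $m_i$ and $m_j$. Additivity of $\lambda$ gives $\ell(m_i,p)+\ell(p,m_j)\approx\ell(m_i,m_j)$. Since the sequence is minimizing, $\ell(x,p)+\ell(p,y)\approx\ell(x,y)$.

\medskip
\underline{The automaton}: Let $Z\in\calZ$ be non-annular. By induction and Proposition \ref{prop:section}, some automaton computes $\ell^Z$ and tracks $s_Z$. Relabel each edge $e$ by the element $s_Z(g)^{-1}s_Z(g\bar e)$ which it determines. We get an automaton $\calA_Z$ over $G$, whose paths from the initial vertex to a terminal vertex have exactly the values $(s_Z(h),\ell^Z(h))$.

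If $g_u$ labels a path from the initial vertex to $u$, the new set $P_{uv}$ is
$$\{(s_Z(g_u)^{-1}s_Z(g_uh),n):(h,n)\text{ belongs to the old }P_{uv}\}.$$
It is splittable by Lemma \ref{lem:lift}. For an annulus, let $\calA_Z$ be a single vertex with a loop labeled by the twist.

Build $\calX$ from a base vertex $*$ as follows. For each $b\in B$, attach a loop of length $K$ with label $b$. Attach each $\calA_Z$ by a trivially labeled arc of length $K-1$ from $*$ to its initial vertex, and by trivially labeled edges from its terminal vertices to $*$. Also attach a reversed copy of each of these pieces, with inverted labels.

Loops at $*$ correspond to sequences of jumps, and their length is the cost. As there are finitely many labels, $\ell$ is comparable to word length. Hence the identity
$$\ell(x,p)+\ell(p,y)-\ell(x,y)\approx2\ell(p,\med(x,p,y))$$
proves the converse in (M1).

Every tight path $c$ of $\calX$ has $|c|\approx\ell(\bar c)$, as do its subpaths. Its trace is therefore aligned. Consider the system on the vertices of $\calX$ whose labels are the sets $P_{uv}$ of the $\calA_Z$, their reversals, and the values of the remaining single edges. A tight path is a run of this system with boundedly many edges per jump. By Lemma \ref{lem:minimizers}, the trace of this run is steady as well as aligned. Proposition \ref{prop:runs} now verifies assumption (2) of Proposition \ref{prop:tighten}, and that proposition gives (M3). \qed

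\section{Removing the directions}\label{sec:undirected}

From now on $Y=S$ has $\xi(S)\ge2$. In this section we replace an automaton computing $\ell$ by an undirected graph. In a \emph{labeled graph}, edges may be traversed in both directions, and reversing an edge inverts its label. A path is \emph{shortest} if it has least length among paths with the same endpoints and label.

\begin{proposition}\label{prop:graph}
There is a finite labeled graph $\Omega$ such that:
\begin{enumerate}
\item For all vertices $u,v$ and all $g\in G$, there is a path from $u$ to $v$ with label $g$. A shortest such path has length $\approx\ell(g)$.
\item The traces of shortest paths are uniformly aligned.
\item There are finitely many splittable sets, each consisting of values of paths between a fixed pair of vertices, such that every shortest path is a concatenation of boundedly many subpaths represented in these sets.
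\end{enumerate}
\end{proposition}

\begin{proof}
Let $\calA$ compute $\ell$, and choose $C\ge1$ so that $|c|\ge\ell(\bar c)-C$ for all its paths. Fix an integer $w\ge2C$.

Let $\calA^w$ be the automaton whose vertices, called \emph{windows}, are the paths of length $w$ in $\calA$. Its edges are the paths of length $w+1$. Each runs from its initial window to its final window, and carries the label of its last edge. Up to a finite set, each set $P_{uv}$ of $\calA^w$ is a translate of one for $\calA$. It is therefore splittable.

Regard $\calA^w$ as a labeled graph. A forward step appends an edge of $\calA$ to the end of the window, and a backward step removes the last edge. A \emph{peak} is a forward step followed immediately by a backward step.

\begin{claim}\label{claim:peaks}
A path in $\calA^w$ of length $n$, with label $g$ and with $k$ peaks, satisfies $n\ge\ell(g)-2C+k$.
\end{claim}

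\begin{proof}
Recording the edges appended and removed gives an undirected path in $\calA$ with the same label. Match forward steps with later backward steps as one matches parentheses. The \emph{height} of a matched pair is the greatest depth of nesting within it, the pair itself included.

If the height is at most $w$, then the appended edge stays in the window until the matching step removes it. So we can delete all pairs of height at most $w$ and still have an undirected path in $\calA$ with label $g$.

Suppose that $\Delta$ steps are deleted and that the new path has $\kappa$ peaks. Every old peak was deleted, so $\Delta\ge2k$. Each new peak is a matched pair of height greater than $w$ whose entire interior was deleted, so $\Delta\ge2w\kappa$. The new path consists of at most $2\kappa+2$ directed or reversed paths of $\calA$. Since $\ell$ is symmetric and subadditive,
$$\ell(g)\le n-\Delta+C(2\kappa+2)\le n-\Delta/2+2C\le n-k+2C.\qedhere$$
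\end{proof}

To form $\Omega$, add an arc with label $b$, called a \emph{bridge}, for each ordered pair of windows and each $b\in B\cup\{1\}$. Give it length $\ell(b)+2C+1$. A shortest path crosses completely each bridge that it enters, except possibly at its two ends. By Claim \ref{claim:peaks}, a shortest path of length $n$ and label $g$ satisfies
\begin{equation}\label{eq:turns}
n\ge\ell(g)-C'+\#\{\text{peaks}\}+\#\{\text{bridges crossed}\}
\end{equation}
for a constant $C'$.

Conversely, $g$ labels a path of length $\ell(g)$ in $\calA$. If $\ell(g)\ge w$, use the first $w$ edges as an initial window and follow the rest in $\calA^w$. Boundedly many bridges then correct the label and the endpoints. If $\ell(g)<w$, boundedly many bridges suffice by themselves. This proves (1), and (2) follows from (M1).

By (1) and \eqref{eq:turns}, a shortest path has boundedly many peaks and bridges. It therefore consists of boundedly many single edges and directed or reversed paths of $\calA^w$. This proves (3).
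\end{proof}

\section{Removing the states}\label{sec:cayley}

In this section we construct the generating set. Our goal is the following.

\begin{theorem}\label{thm:cayley}
The group $G$ has a finite symmetric generating set $A$ whose geodesics are uniformly aligned and whose word length $|\cdot|_A$ is finite-state.
\end{theorem}

The maximal finite normal subgroup $N$ of $G$ fixes every curve, since it centralizes a power of each Dehn twist. The projections are thus defined on $G/N$, and Proposition \ref{prop:runs}, Lemma \ref{lem:length}, (M1) and Proposition \ref{prop:graph} pass to $G/N$ by lifting elements.

Suppose that the theorem holds for $G/N$. Take the preimage of its generating set together with $N\setminus\{1\}$. Word length in $G$ then agrees with word length in $G/N$, except on $N$, so both conclusions hold for $G$. We therefore replace $G$ by $G/N$ for the rest of this section.

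\subsection{A malnormal free subgroup}

We fix a malnormal subgroup $F<G$, free of rank two, such that its orbit map to $\calC(S)$ is a quasi-isometric embedding and $d_W$ is uniformly bounded on $F\times F$ for proper $W$.

Such a subgroup exists. The group $G$ contains a hyperbolically embedded free group of rank two, and this is malnormal \cite[Theorem 2.24 and Proposition 4.33]{DGO17}. It is Morse by \cite{Sis16}, hence stable, hence convex cocompact \cite{DT15}. The two metric properties hold for convex cocompact subgroups \cite{KL08}.

Regard each coset $gF$ as a Cayley tree. For a segment $J$ in one of these trees, let $P_J(z)\in J$ be a point closest to $z$ in $\calC(S)$. All constants in the next lemma are independent of $J$.

\begin{lemma}\label{lem:free}
The following hold.
\begin{enumerate}
\item The segment $J$ is aligned, and $(z,P_J(z),u)$ is aligned for every $u\in J$.
\item If $P_J(z)$ and $P_J(z')$ are sufficiently far apart, then every point of $J$ between them is between $z$ and $z'$.
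\item If $J'$ lies in another coset, then $P_J(J')$ has bounded diameter. If it lies in the same coset, this diameter exceeds the length of $J\cap J'$ by at most a constant.
\end{enumerate}
\end{lemma}

\begin{proof}
In $\calC(S)$, items (1) and (2) are standard properties of projection to a quasi-geodesic. In proper domains, (1) holds because $J$ has bounded projection. For (2), the curves $\partial W$ cannot be near both a geodesic from $z$ to $P_J(z)$ and a geodesic from $z'$ to $P_J(z')$. By (P2), one of $z,z'$ projects close to $\pi_W(J)$, which gives alignment in $W$.

For (3), on the coset containing $J$ the map $P_J$ is close to projection in the tree. So suppose that $J\subset F$ and $J'\subset gF\ne F$. By (P1), any point between two points of $gF$ is close to $gF$. If $P_J(J')$ is large, (2) therefore gives a long segment of $J$ in a bounded neighborhood of $gF$. Then there are distinct $u,u'\in J$ and a single element $b$ with $ub,u'b\in gF$. This gives $1\ne u'u^{-1}\in F\cap gFg^{-1}$, contradicting malnormality.
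\end{proof}

\subsection{Tags}

Let $\Omega$ have $r$ vertices. For a large integer $k$, take a positive word of length $2^k$ in a basis of $F$ in which no subword of length $k$ occurs twice; a de Bruijn sequence provides one. Cut from it disjoint subwords $t_u$ of length $T=\lfloor2^k/r\rfloor$, one for each vertex $u$. We call these words \emph{tags}. Translates of the segments $[1,t_u]$ and $[1,t_v]$ share fewer than $k$ edges, unless $u=v$ and the translates coincide.

Let $A$ consist of the nontrivial elements among
$$a(e)=t_u^{-1}\,\bar e\,t_v,$$
where $e$ is an edge of $\Omega$, traversed in either direction, from $u$ to $v$. This set is finite and symmetric. It generates $G$ by Proposition \ref{prop:graph}(1).

Given a geodesic word over $A$, choose an edge for each letter, and group the edges into maximal paths of $\Omega$. Suppose that the $i$th path runs from $u_{i-1}$ to $v_i$ and has label $g_i$. The word represents
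\begin{equation}\label{eq:word}
t_{u_0}^{-1}\,g_1\,\tau_1\,g_2\,\tau_2\cdots\tau_{n-1}\,g_n\,t_{v_n},\qquad\tau_i=t_{v_i}t_{u_i}^{-1},\quad v_i\ne u_i.
\end{equation}
We call the factors $\tau_i$ \emph{switches}. Each of the $n$ paths is shortest in $\Omega$.

Put $q_0=t_{u_0}^{-1}$, $p_i=q_{i-1}g_i$ and $q_i=p_i\tau_i$, and let $J_i$ be the tree segment from $p_i$ to $q_i$. Switches cost nothing. The next lemma shows that a geodesic nevertheless uses one only to make definite progress in $\calC(S)$.

\begin{lemma}\label{lem:switch}
If $k$ is large enough, there are points $z_0=q_0$, $z_i\in J_i$ for $0<i<n$, and $z_n=p_n$ which form a uniformly aligned and steady sequence.
\end{lemma}

\begin{proof}
In this proof all constants are independent of $k$.

The segment $J_i$ has length at least $2T-2k$. It lies in the union of two translates of tags, both ending at the vertex $p_it_{v_i}=q_it_{u_i}$ of our geodesic. These vertices are distinct for different $i$, so all the translates are distinct. By Lemma \ref{lem:free}(3), $P_{J_i}(J_{i\pm1})$ has diameter $O(k)$.

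Fix $i$ and write $J=J_i$, $p=p_i$, $q=q_i$, $x=q_{i-1}$ and $y=p_{i+1}$. Let $x'=P_J(x)$ and $y'=P_J(y)$. The two paths of $\Omega$ adjacent to this switch could be replaced by one path with the same outer endpoints and label $x^{-1}y$. Since the word is geodesic, Proposition \ref{prop:graph}(1) gives
$$\ell(x,p)+\ell(q,y)\le\ell(x,y)+O(1)\le\ell(x,x')+\ell(x',y')+\ell(y',y)+O(1).$$
By Lemma \ref{lem:free}(1) and (M1), it follows that
$$\ell(p,x')+\ell(y',q)\le\ell(x',y')+O(1).$$

If $y'$ preceded $x'$ on $J$, additivity along $J$ would force $\ell(p,q)=O(1)$, which is false for large $k$. So $x'$ precedes $y'$, and $\ell(p,q)\le2\ell(x',y')+O(1)$. Thus $[x',y']$ has length at least $cT$ for a constant $c>0$. Let $z_i$ be a vertex nearest its midpoint.

The point $z_{i-1}$ either equals $x$ or lies with $x$ in $J_{i-1}$, so it projects within $O(k)$ of $x'$. Similarly, $z_{i+1}$ projects within $O(k)$ of $y'$. Since $k/T\to0$, Lemma \ref{lem:free}(2) shows that $(z_{i-1},z_i,z_{i+1})$ is uniformly aligned for large $k$. Moreover, $d_S(z_i,z_{i\pm1})\to\infty$ uniformly as $k\to\infty$.

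For large $k$, the local-to-global principle for broken geodesics in $\calC(S)$ shows that $(z_i)$ is uniformly aligned in $S$, and that $d_S(z_i,z_j)$ is at least a large multiple of $|i-j|$. Hence the indices in Lemma \ref{lem:localize} satisfy $j-i\le2$ for every proper $W$. Since consecutive triples are aligned, the whole sequence is aligned.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cayley}}

Fix $k$ as in Lemma \ref{lem:switch}; constants may now depend on it. The $i$th path in \eqref{eq:word} has aligned trace, and its endpoints are close to $z_{i-1}$ and $z_i$. The concatenation of these traces is therefore aligned. Each vertex of the geodesic differs from the corresponding point of a trace by a tag, so geodesics are uniformly aligned.

Now form a system on the vertices of $\Omega$, with the following edges:
\begin{itemize}
\item the splittable sets of Proposition \ref{prop:graph}(3);
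\item an edge labeled $\{(t_vt_u^{-1},0)\}$ from $v$ to $u$, for all $v\ne u$;
\item edges labeled $\{(t_u^{-1},0)\}$ from a new source to each $u$, and edges labeled $\{(t_u,0)\}$ from each $u$ to a new sink.
\end{itemize}
Every run from source to sink has a value $(g,m)$ with $m\ge|g|_A$. By \eqref{eq:word}, every pair $(g,|g|_A)$ is the value of a run with boundedly many edges between consecutive switches. Its trace is aligned, and it is steady by Lemma \ref{lem:switch}.

By Proposition \ref{prop:runs}, the graph of $|\cdot|_A$ splits inside $\{(g,m):m\ge|g|_A\}$. Lemma \ref{lem:length} shows that $|\cdot|_A$ is finite-state. \qed

\section{Counting and contraction}\label{sec:proofs}

In this section we deduce the results of the introduction. Let $G=\Mod(S)$, and let $A$ be as in Theorem \ref{thm:cayley}.

\begin{proof}[Proof of Theorem \ref{thmi:growth}]
Let $\mathrm{Cone}(g)=\{h:|gh|_A=|g|_A+|h|_A\}$. Define the \emph{type} of $g$ to be this set together with the function
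$$h\longmapsto|gh|_A-|g|_A\qquad\text{on }\mathrm{Cone}(g)\cdot(A\cup\{1\}).$$
Since geodesics are uniformly aligned, there is a $D$ such that $g\cdot h$ is $D$-aligned for all $h$ in the domain of this function. Elements in the same class of the partition in Definition \ref{defn:fs} therefore have the same cone and the same type. So there are finitely many types.

The type of $g$ determines which $a\in A$ lie in $\mathrm{Cone}(g)$. For each such $a$, it also determines the type of $ga$. The types are thus the states of a deterministic automaton which accepts exactly the geodesic words. This proves (1).

Order $A$. For $g\ne1$, let $a(g)$ be the first letter $a$ with $|ga^{-1}|_A<|g|_A$. It is determined by the type of $g$. Keep only the transitions $g\to ga$ for which $a=a(ga)$. By induction on length, the resulting automaton accepts exactly one word for each element of $G$, and that word is geodesic. This proves (2).

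Let $M$ be the transition matrix of this last automaton. The growth series is the sum of the entries in the row of $(I-zM)^{-1}$ belonging to the type of $1$. It is therefore rational, proving (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmi:geodesics}]
A geodesic is uniformly aligned and has bounded steps in every $\calC(W)$. Its projection is therefore a uniform unparameterized quasi-geodesic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cori:contract}]
Let $f$ be pseudo-Anosov. The subgroup $\langle f\rangle$ quasi-isometrically embeds in $\calC(S)$ and has uniformly bounded projections to proper domains \cite{MM99,MM00}. Let $P:G\to\langle f\rangle$ be closest-point projection, measured in $\calC(S)$. Constants may now depend on $f$.

Suppose that $P(z)$ and $P(z')$ are far apart, and let $\gamma$ be an $A$-geodesic from $z$ to $z'$. Choose $u\in\langle f\rangle$ between $P(z)$ and $P(z')$, at a large but bounded distance from $P(z)$. By Theorem \ref{thmi:geodesics}, some $m\in\gamma$ is close to $u$ in $\calC(S)$.

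Let $W$ be proper. If $\partial W$ is far from $u$ in $\calC(S)$, then $d_W(m,u)\le E$ by (P2). Otherwise $\partial W$ is far from the geodesics joining $z$ to $P(z)$ and $z'$ to $P(z')$. In that case $\pi_W(z)$ and $\pi_W(z')$ are both close to $\pi_W(u)$, and by alignment so is $\pi_W(m)$.

By (P1), $m$ is close to $u$ in $G$. So $\gamma$ passes close to $P(z)$, and likewise to $P(z')$. Thus $\langle f\rangle$ is strongly constricting, which is equivalent to being strongly contracting \cite[Section 2]{ACT15}.

Finally, Yang \cite{Yan19} proved that a non-elementary group acting properly and cocompactly on a geodesic space with a strongly contracting element has purely exponential growth. Applied to the Cayley graph, this gives the estimate for balls.
\end{proof}

\end{document}
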